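\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dZ}{\mathbb{Z}^6}
\newcommand{\tZ}{\widetilde{\mathbb{Z}}^6}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tC}{\widetilde{\mathcal{C}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}

\title{Logarithmic corrections for critical Gaussian Free Field percolation on the six-dimensional metric graph}
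\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the critical percolation clusters of the Gaussian Free Field (GFF) on the metric graph of $\dZ$. Six is the upper critical dimension of this model, and the only dimension in which the order of the one-arm probability was unknown.

We show that the cluster of the origin reaches distance $r$ with probability of order $r^{-2}(\log r)^{1/2}$. We also show that it has at least $n$ vertices with probability asymptotic to $An^{-1/2}(\log n)^{1/4}$, for an explicit constant $A$. As consequences, we identify the near-critical volume scale, and we prove that the random walk on a critical cluster leaves a ball faster than mean-field theory predicts.

The proof rests on a law of large numbers for the Green potential of a cluster, which determines its own normalisation, and on a subharmonicity property of connection probabilities.
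\end{abstract}

\section{Introduction}

\subsection{Context and motivation}
On a regular tree, a level-set cluster of the GFF is a branching process. Conchon-Kerjan~\cite{CK} proved that the random walk on a supercritical cluster is ballistic, and asked whether the critical cluster and its random walk behave as they do for Galton-Watson trees. \v{C}ern\'y and Locher~\cite{CL} have since shown that large critical clusters converge to the Continuum Random Tree.

One reason to study trees is that they should describe percolation on $\mathbb Z^d$ for $d>6$. For Bernoulli percolation in high dimensions, this has been confirmed in detail, both for the clusters and for the walk~\cite{KN,CCF,GHL}. At $d=6$, the tree description is predicted to fail by powers of logarithms~\cite{EGG}. This prediction remains open for short-range Bernoulli percolation.

For the GFF, the critical regime on $\mathbb Z^d$ has been understood through the metric graph version of the model, introduced by Lupu~\cite{Lupu}, whose critical level is $0$. Let $\theta(r)$ be the probability that the critical cluster of the origin reaches distance $r$. After work of Ding and Wirth~\cite{DW}, of Drewitz, Pr\'evost and Rodriguez~\cite{DPR23,DPRarm,DPRlow} and of Cai and Ding~\cite{CDhigh,CDlow}, it is known that
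\[
\theta(r)\asymp r^{1-d/2}\quad(3\le d\le5),\qquad \theta(r)=r^{-2+o(1)}\quad(d=6),\qquad \theta(r)\asymp r^{-2}\quad(d\ge7).
\]
These exponents had been conjectured by Werner~\cite{W21}. The order of the volume tail is also known for $d\neq6$, see~\cite{CDhigh,CDiic,DPRvol}. For $d=6$, a logarithmic correction was expected. To our knowledge, it was not known that $r^2\theta(r)$ is unbounded, nor that it is at most a power of $\log r$. In this paper we determine the correction.

\subsection{Setting}
Let $G(x,y)=G(y-x)$ be the Green function of the simple random walk (SRW) on $\dZ$, and let $g:=G(0)$. The \textbf{metric graph} $\tZ$ is obtained by replacing each edge of $\dZ$ by an interval.

Let $X$ be the Brownian motion on $\tZ$, and let $\ell$ be its field of local times. The successive vertices visited by $X$ form a SRW $S$, called its \textbf{skeleton}. We normalise $\ell$ so that, given $S$, the visits of $S$ carry i.i.d.\ exponential local times of mean $1$. The Green function of $X$ then extends $G$, and for $y\in\dZ$ the function $G(\cdot,y)$ is affine on each edge.

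A compact set $K\subset\tZ$ has an \textbf{equilibrium measure} $e_K$. It is the measure on $K$ such that $X$ started from $\xi$ hits $K$ with probability $\int G(\xi,\cdot)\,de_K$. Its total mass is the \textbf{capacity} $\capa(K)$.

The GFF $\varphi$ is the continuous centred Gaussian field on $\tZ$ with covariance $G$. For $x\in\dZ$, let $\tC_x$ be the closure of the component of $x$ in $\{\varphi\ne0\}$, and let $\cC_x:=\tC_x\cap\dZ$. These sets are a.s.\ bounded~\cite{Lupu}. We write $x\lr y$ if $y\in\cC_x$, and $x\lr A$ if $\cC_x\cap A\ne\emptyset$.

Let $|x|$ be the supremum norm, $B(r):=\{x\in\dZ:|x|\le r\}$ and $\partial B(r):=\{x\in\dZ:|x|=r\}$. Set
\[
\theta(r):=\dP(0\lr\partial B(r)),\qquad \fa:=\frac{3\sqrt3}{\pi^2\sqrt g}.
\]

\subsection{Results}
\begin{theorem}[Radius, volume and capacity]\label{thm:main}
The following statements hold on $\tZ$.
\begin{enumerate}
\item[(i)] There exist $c,C>0$ such that for every integer $r\ge2$,
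\[
c\,\frac{\sqrt{\log r}}{r^2}\le\theta(r)\le C\,\frac{\sqrt{\log r}}{r^2}.
\]
\item[(ii)] As $n\to\infty$,
\[
\dP(|\cC_0|\ge n)\sim\frac{2}{\pi^2}\Big(\frac3g\Big)^{3/4}\,\frac{(\log n)^{1/4}}{\sqrt n}.
\]
\item[(iii)] Conditionally on $|\cC_0|\ge n$, the ratio $|\cC_0|/(\capa(\tC_0)\sqrt{\log n})$ converges in probability to $\fa$.
\end{enumerate}
\end{theorem}

For the cluster of the origin in the level-set $\{\varphi>0\}$, the probabilities in (i) and (ii) are halved. More generally, let $\mathcal K^h$ be the vertex set of the component of $0$ in $\{\varphi>h\}$.

\begin{corollary}[Near-critical clusters]\label{cor:near}
Fix $\lambda>0$. If $h\to0$ with $h\ne0$, and $n\sim2\sqrt2\,\lambda\fa\,h^{-2}\sqrt{\log(1/|h|)}$, then
\[
\dP(n\le|\mathcal K^h|<\infty)\sim\frac{|h|}{2\pi\sqrt{2g}}\int_\lambda^\infty s^{-3/2}e^{-s}\,ds.
\]
\end{corollary}

We view $\cC_0$ as a graph, whose edges are those contained in $\tC_0$. Let $\mathsf t_r$ be the quenched expected time for the SRW on $\cC_0$, started from $0$, to reach $\partial B(r)$. The mean-field order of $\mathsf t_r$ is $r^6$.

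\begin{corollary}[Random walk]\label{cor:walk}
There exists $C>0$ such that for all $r\ge2$, $|x|\ge r^2$ and $\lambda\ge1$,
\[
\dP\big(\mathsf t_r\ge\lambda r^6(\log r)^{-1/2}\,\big|\,0\lr x\big)\le C\lambda^{-1/4}.
\]
\end{corollary}

\subsection{Proof strategy}
Let $X$ be independent of $\varphi$. The central quantities are
\begin{equation}\label{eq:fm}
f(x):=\dP(X\text{ started from }x\text{ hits }\tC_0),\qquad m(r):=\sum_{y\in B(r)}G(y)f(y).
\end{equation}

\noindent\textbf{I. The potential of a cluster.} By Dynkin's isomorphism, a large cluster seen from one of its points $z$ resembles a Brownian path from $z$, together with the clusters of an independent field that this path hits. So for a cluster of radius $r$, the potential $\sum_yG(z,y)$, summed over the vertices $y$ of the cluster, has mean about $m(r)$. Logarithmically many scales contribute to this potential, and we show that it is concentrated.

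\medskip
\noindent\textbf{II. Self-consistency.} A set whose potential is everywhere close to $m$ has an equilibrium measure close to $1/m$ times its counting measure. With $\tau(x):=\dP(0\lr x)$, this gives $f(x)\sim(G*\tau)(x)/m(|x|)$. Inserting this into~\eqref{eq:fm} yields a closed equation for $m$, whose solution is $m(r)\sim2\fa\sqrt{\log r}$.

\medskip
\noindent\textbf{III. One arm.} The function $y\mapsto\dE[|\varphi_y|;y\lr\partial B(R)]$ is subharmonic inside $B(R)$. This remains true once some clusters have been removed. We remove the clusters hit by a sparse independent set, so that the removed vertices have density about $m(r)/r^2$. A SRW hits them within distance $r$ with probability bounded from below. This produces a contracting recursion, from which $\theta(r)\le Cm(r)/r^2$ follows.

\subsection{Open questions and related works}
\textbf{Origin of the ideas.} Estimating a capacity through the concentration of a potential goes back to Lawler's work on random walks in four dimensions~\cite{Lawler}. The description of a conditioned cluster by an added path is closely related to Werner's switching identity~\cite{W25}, but we only need Dynkin's isomorphism. Clusters are used as obstacles for a random walk in~\cite{DPRarm,DPRlow,CDlow}. Our recursion has the same shape as that of Kozma and Nachmias~\cite{KN}. The law of $\capa(\tC_0)$ is due to~\cite{DW,DPR22}.

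\medskip
\noindent\textbf{Other models.} Hutchcroft~\cite{Hut} obtained the same power $(\log n)^{1/4}$, by different methods, for long-range Bernoulli percolation at its upper critical dimension. For short-range Bernoulli percolation on $\dZ$, the predicted power is $2/7$~\cite{EGG}. Our arguments use the metric graph in an essential way, and do not apply to the level-sets of the discrete GFF.

\medskip
\noindent\textbf{Scaling limit and random walk.} We do not prove that $r^2\theta(r)/\sqrt{\log r}$ converges. This should follow from the convergence of large clusters to super-Brownian motion. Corollary~\ref{cor:walk} is one-sided, and we expect the effective resistance to carry a further logarithmic factor. See~\cite{GN} for the walk on these clusters in high dimensions.

\subsection{Plan of the paper}
Section~\ref{sec:basic} gathers the known results that we use, and their first consequences. In Section~\ref{sec:pot}, we compute the asymptotics of $f$ and $m$. In Section~\ref{sec:arm}, we prove Theorem~\ref{thm:main}(i). The remaining statements are proved in Section~\ref{sec:vol}. Two moment estimates are postponed to the Appendix.

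\subsection{Further definitions and conventions}
We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The constants $c,C>0$ may change from line to line. We let $\jb x:=\max(|x|,1)$, and $\|x\|$ is the Euclidean norm.

For $A\subset\dZ$, the set $A^+$ consists of $A$ and its neighbours. For $\Gamma\subset\tZ$, we let
\[
\cC(\Gamma):=\{v\in\dZ:\tC_v\cap\Gamma\ne\emptyset\}.
\]
Paths are identified with their ranges. If a path $\Gamma$ starts from a vertex and has skeleton $\gamma$, then $\cC(\gamma)\subset\cC(\Gamma)\subset\cC(\gamma^+)$. The time at which $X$ hits $\partial B(r)$ is $\sigma_r$.

\section{Loops, paths and interlacements}\label{sec:basic}

\subsection{The Green function}
We have $|G(x)-G(x')|\lesssim\jb x^{-5}$ for neighbours $x,x'$, and as $|x|\to\infty$,
\begin{equation}\label{eq:green}
G(x)\sim3\pi^{-3}\|x\|^{-4},\qquad (G*G)(x)\sim9\pi^{-3}\|x\|^{-2}.
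\end{equation}
The gradient bound and the first equivalence are classical~\cite{Lawler}. The second equivalence follows from the first by a Riemann sum, since $\Delta\|x\|^{-2}=-4\|x\|^{-4}$ in $\mathbb R^6$. Splitting sums into dyadic scales gives, uniformly in $v\in\dZ$ and $j\ge1$,
\begin{equation}\label{eq:sums}
\sum_yG(v,y)\jb y^{-4}\lesssim\jb v^{-2},\qquad\sum_{|y|\le2\jb v}G(y)\jb{y-v}^{-2}\lesssim1,\qquad\sum_{|y|=j}G(v,y)\lesssim j.
\end{equation}

\subsection{Loops and the Markov property}
For a closed set $K\subset\tZ$, let $G_K$ be the Green function of $X$ killed on $K$. Let $\varphi^K$ be the GFF with covariance $G_K$, which vanishes on $K$.

\begin{proposition}[\cite{Lupu}]\label{prop:lupu}
The following statements hold for $\varphi$, and likewise for each $\varphi^K$.
\begin{enumerate}
\item[(a)] The field $\varphi^2/2$ is the occupation field of a Poisson process of Brownian loops, and $(\varphi^K)^2/2$ is the occupation field of the loops that avoid $K$. Given $|\varphi|$, the signs of the components of $\{\varphi\ne0\}$ are independent and uniform.
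\item[(b)] Let $K'$ be the union of the clusters $\tC_v$ over a finite set of vertices $v$. Given $K'$, the field outside $K'$ is a GFF with zero boundary condition on $K'$.
\item[(c)] $\dP(x\lr y)=\frac2\pi\arcsin\big(G(x,y)/\sqrt{G(x,x)G(y,y)}\big)$.
\end{enumerate}
\end{proposition}

By (a), we can couple the fields so that $|\varphi^K|\le|\varphi|$, and increasing functionals of $|\varphi|$ satisfy the Harris inequality. Conditioning on $\tC_y$ and using (b) and this coupling, we get for every deterministic closed set $\Gamma$:
\begin{equation}\label{eq:bk}
\dP(y,y'\in\cC(\Gamma),\ y\not\lr y')\le\dP(y\in\cC(\Gamma))\,\dP(y'\in\cC(\Gamma)).
\end{equation}
By (c), $\tau\asymp G$ and $\tau(x)\sim\frac{2}{\pi g}G(x)$. We write $\tau(x,y):=\tau(y-x)$.

By symmetry, $X$ started from $x$ hits $\tC_y$ with probability $f(y-x)$. The skeleton hits $\cC_y^+$ with probability at most $f^+(y-x)$, where $f^+(x):=\sum_{e\in\{0\}^+}f(x+e)$. Counting the visits of $S$ to $\cC_0^+$ gives $\tau(x)\le f(x)\lesssim\jb x^{-2}$. Hence $m\ge1$, and for $1\le s\le t$,
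\begin{equation}\label{eq:slow}
0\le m(t)-m(s)\lesssim1+\log(t/s).
\end{equation}
In particular, $\sum_{y\in B(4r)}G(y)f^+(y)\lesssim m(r)$.

\subsection{Isomorphism theorems}
For $x,y\in\dZ$, let $\dQ_{x,y}$ be the joint law of $\varphi$ and of an independent path $\Gamma$. Here $\Gamma$ is $X$ started from $x$, conditioned to hit $y$, and stopped at its last visit to $y$. Its skeleton equals a given path $\gamma:x\to y$ with probability $12^{-|\gamma|}/G(x,y)$, and the visits of the skeleton again carry i.i.d.\ exponential local times.

Up to a stopping time $\sigma$ that precedes the hitting time of $y$, the path $\Gamma$ has density $G(X_\sigma,y)/G(x,y)$ with respect to $X$. After $\sigma$, it continues with the law $\dQ_{X_\sigma,y}$.

\begin{proposition}[Dynkin, Eisenbaum; see {\cite[Section 8.1]{MR}}]\label{prop:iso}
For every bounded measurable $F$ and every $a>0$,
\begin{align}
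\dE[\varphi_x\varphi_yF(\varphi^2/2)]&=G(x,y)\,\dQ_{x,y}[F(\varphi^2/2+\ell)],\label{eq:dynkin}\\
\dE[(\varphi_x+a)F((\varphi+a)^2/2)]&=a\,\dE[F((\varphi+a)^2/2+\ell)].\label{eq:eisen}
\end{align}
In~\eqref{eq:dynkin}, $\ell$ is the local time of $\Gamma$. In~\eqref{eq:eisen}, it is the total local time of $X$ started from $x$.
\end{proposition}

We will apply these identities to unbounded $F\ge0$ for which the left integrand is non-negative. This is allowed by monotone convergence.

For $a>0$, let $\widetilde\cI$ be the random interlacements on $\tZ$ at level $a^2/2$, independent of $\varphi$, and let $\ell^{\cI}$ be their local time. The set $\widetilde\cI$ is a translation invariant union of infinite Brownian trajectories. It misses a compact set $K$ with probability $e^{-a^2\capa(K)/2}$. Let $\cG_a:=\cC(\widetilde\cI)$.

\begin{proposition}[{\cite{Lupu}, \cite[Theorem 2.4]{Szn}}]\label{prop:ri}
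Let $\psi:=(\varphi^2+2\ell^{\cI})^{1/2}$ on $\widetilde\cI$ and on the components of $\{\varphi\ne0\}$ that meet $\widetilde\cI$, and let $\psi:=\varphi$ elsewhere. Then $\psi$ has the law of $\varphi+a$.
\end{proposition}

Thus $\cG_a$ is the set of vertices in the unbounded components of $\{\psi\neq0\}$. Outside these components, the sign of $\psi$ is symmetric. Therefore,
\begin{equation}\label{eq:ri}
\dE[|\psi_0|;0\in\cG_a]=a,\qquad\dP(0\in\cG_a)=\dE[\sgn(\varphi_0+a)]\sim a\sqrt{2/(\pi g)}\quad\text{as }a\to0.
\end{equation}
We also have $\dP(0\in\cG_a)=1-\dE[e^{-a^2\capa(\tC_0)/2}]$. Karamata's Tauberian theorem then gives the known tail
\begin{equation}\label{eq:captail}
\dP(\capa(\tC_0)>t)\sim\frac{2}{\pi\sqrt{gt}}\qquad\text{as }t\to\infty.
\end{equation}

\subsection{Conditioning on a connection}
The local time of $\Gamma$ is positive in the interior of its range. So under $\dQ_{x,y}$, the cluster of $x$ for the field $\varphi^2/2+\ell$ has vertex set $\cC(\Gamma)$, and it contains every edge crossed by $\Gamma$.

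\begin{lemma}\label{lem:cond}
Let $x,y,v\in\dZ$.
\begin{enumerate}
\item[(i)] If $x\ne y$, then $\dP(\varphi^2/2\in E\mid x\lr y)\lesssim\dQ_{x,y}(\varphi^2/2+\ell\in E)^{1/3}$ for every measurable $E$.
\item[(ii)] If $F\ge0$ is a non-decreasing function on subsets of $\dZ$, then
\[
\dE[F(\cC_x);x\lr y]\lesssim\sum_{\gamma:x\to y}12^{-|\gamma|}\,\dE[F(\cC(\gamma^+))].
\]
\item[(iii)] $\dQ_{x,y}(v\in\cC(\Gamma))\lesssim\jb{v-x}^{-2}+\jb{v-y}^{-2}$.
\item[(iv)] If $|v-y|\ge|x-y|/2$, then $\dP(v\in\cC_x\mid x\lr y)\lesssim f^+(v-x)+\jb{x-y}^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\ne y$ and $H\ge0$. Apply~\eqref{eq:dynkin} to the functional $H\one_{\{x\lr y\}}/|\varphi_x\varphi_y|$. Since $\varphi_x\varphi_y>0$ on $\{x\lr y\}$, we obtain
\[
\dE[H(\varphi^2/2);x\lr y]\le G(x,y)\,\dQ_{x,y}\big[(\ell_x\ell_y)^{-1/2}H(\varphi^2/2+\ell)\big].
\]
Given $\varphi$ and the skeleton, $\ell_x$ and $\ell_y$ dominate two independent exponential variables. So $(\ell_x\ell_y)^{-3/4}$ has bounded conditional mean. Now (i) follows from H\"older's inequality. For (ii), bound $\cC(\Gamma)$ by $\cC(\gamma^+)$ and integrate out the local times. When $x=y$, the path of length zero gives (ii).

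The skeleton visits $w$ on average $G(x,w)G(w,y)/G(x,y)\lesssim G(x,w)+G(w,y)$ times. Multiplying by $\dP(w\in\cC_v^+)\lesssim G(v,w)$ and summing over $w$ proves (iii).

For (iv), let $T$ be the hitting time of $\cC_v^+$ by $S$ started from $x$, and let $k:=|x-y|$. By (ii),
\[
\dP(v\in\cC_x,\ x\lr y)\lesssim\dE[G(S_T,y);T<\infty].
\]
The event $\{|S_T-y|\ge k/4\}$ contributes at most $CG(x,y)f^+(v-x)$. Its complement contributes at most
\[
C\sum_{|w-y|<k/4}G(x,w)G(v,w)G(w,y)\lesssim\jb{x-y}^{-6}.
\]
Dividing by $\tau(x,y)$ concludes the proof.
\end{proof}

\section{The potential of a cluster}\label{sec:pot}

\subsection{An a priori bound}
\begin{lemma}\label{lem:apriori}
For $r\ge2$, we have $m(r)^2\gtrsim\log r$.
\end{lemma}

\begin{proof}
Fix $x$. Let $k:=\jb x$ and $A:=\{z:k\le|z|\le2k\}$. Let $Z$ be the number of visits to $\cC_0\cap A$ of the SRW started from $x$. Then
\[
\dE[Z]=\sum_{z\in A}G(x,z)\tau(z)\asymp k^{-2}.
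\]
By Lemma~\ref{lem:cond}(iv), applied conditionally on $z\lr0$,
\[
\dE[Z^2]\lesssim\sum_{z\in A}G(x,z)\tau(z)\sum_{v\in A}G(z,v)\big(f^+(v-z)+k^{-2}\big)\lesssim k^{-2}m(k).
\]
Hence $f(x)\ge\dP(Z>0)\gtrsim\jb x^{-2}/m(\jb x)$. Inserting this in~\eqref{eq:fm} gives
\[
m(r)\gtrsim\frac1{m(r)}\sum_{x\in B(r)}\jb x^{-6}\gtrsim\frac{\log r}{m(r)}.\qedhere
\]
\end{proof}

\subsection{A law of large numbers}
For $X$ started from $0$ and $\rho\in\mathbb N$, let
\[
U_\rho:=\sum_{y\in B(\rho)}G(y)\,\one_{\{y\in\cC(X[0,\sigma_\rho])\}}.
\]

\begin{proposition}\label{prop:lln}
For every $\varepsilon\in(0,1)$ and all $\rho$ large enough,
\[
\dP\big(U_\rho\le(1-\varepsilon)m(\rho)\big)\le\exp\big(-c\varepsilon^2m(\rho)^{1/3}\big).
\]
Moreover, $U_\rho/m(\rho)\to1$ in probability.
\end{proposition}

We cut $B(\rho)$ into annuli and use only the loops inside each annulus. For integers $1\le s<t$, let $D:=\{y\in\dZ:s<|y|<t\}$. Let $\widetilde D$ be the union of $D$ and of the open edges incident to $D$. For $y\in D$, let $\tC^D_y\subset\tC_y$ be the cluster of $y$ defined from the loops contained in $\widetilde D$. Set
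\[
V_{s,t}:=\sum_{y\in D}G(y)\,\one_{\{\tC^D_y\cap X[\sigma_s,\sigma_t]\ne\emptyset\}}.
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:block}
Let $t\ge8s$ and $\Delta:=m(t)-m(s)$. If $X$ starts from any $x\in\partial B(s)$, then
\[
\dE[V_{s,t}]\ge\Delta-C\qquad\text{and}\qquad\dE[V_{s,t}^2]\lesssim(\Delta+1)^2+(\Delta+1)^{1/2}m(t).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lln}]
Write $m:=m(\rho)$ and $\delta:=m^{2/3}$. Both tend to infinity by Lemma~\ref{lem:apriori}. By~\eqref{eq:slow}, we can choose integers $1=s_0<\dots<s_n\le\rho$ such that
\[
\delta\le m(s_i)-m(s_{i-1})\le\delta+C\quad(1\le i\le n),\qquad m-m(s_n)<\delta.
\]
Then $n\delta\sim m$. For large $\rho$, \eqref{eq:slow} also forces $s_i\ge8s_{i-1}$.

Let $V_i:=V_{s_{i-1},s_i}$, so that $\sum_iV_i\le U_\rho$. The corresponding sets $\widetilde D$ are disjoint, so their loops are independent. We apply the strong Markov property of $X$ and Lemma~\ref{lem:block}. Given $V_1,\dots,V_{i-1}$, the variable $V_i$ has mean at least $\delta-C$, and second moment at most $C(\delta^2+\delta^{1/2}m)\lesssim\delta^2$.

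For $u\ge0$ we have $e^{-u}\le1-u+u^2/2$. Hence, for $\lambda>0$ and $\rho$ large,
\begin{align*}
\dP\big(U_\rho\le(1-\varepsilon)m\big)&\le\exp\big(\lambda(1-\varepsilon)m-\lambda n(\delta-C)+C\lambda^2n\delta^2\big)\\
&\le\exp\big(-\lambda\varepsilon m/2+C\lambda^2m\delta\big).
\end{align*}
Taking $\lambda=\varepsilon/(4C\delta)$ proves the first statement. The second follows from the first, because $\dE[U_\rho]\le m$.
\end{proof}

\subsection{Typical points of a cluster}
Fix $\varepsilon\in(0,1/6)$, and let $r$ be large. Set
\[
L:=\log r,\qquad\Omega:=\{z\in\dZ:r/L\le|z|\le rL/2\},\qquad U(\xi):=\sum_{y\in\cC_0\cap B(rL)}G(\xi,y)\quad(\xi\in\tZ).
\]
Say that a vertex $z\in\cC_0$ is \textbf{low} if $z\notin\Omega$ or $U(z)<(1-\varepsilon)m(r)$. Say that it is \textbf{high} if $z\notin\Omega$ or $U(z)>(1+\varepsilon)m(r)$.

If $z'$ is a neighbour of $z$, then by~\eqref{eq:green}, $G(z',y)\ge(1-\varepsilon)G(z,y)$ for all but $C_\varepsilon$ vertices $y$. Moreover, $U$ is affine on edges. So for large $r$,
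\begin{equation}\label{eq:edge}
\text{if $z\in\cC_0$ is not low, then $U\ge(1-3\varepsilon)m(r)$ on all edges incident to $z$.}
\end{equation}

\begin{proposition}\label{prop:typical}
As $r\to\infty$, uniformly in $z\in\Omega$,
\[
\dP(z\text{ is low}\mid0\lr z)=o(L^{-2})\qquad\text{and}\qquad\dP(z\text{ is high}\mid0\lr z)=o(1).
\]
\end{proposition}

\begin{proof}
We work under $\dQ_{z,0}$, with $\cC(\Gamma)$ in place of $\cC_0$. Let $\rho:=\lfloor r/(4L)\rfloor$. By~\eqref{eq:slow} and Lemma~\ref{lem:apriori},
\[
m(\rho)=m(r)-O(\log L)\sim m(r).
\]
Let $\sigma$ be the time at which $\Gamma$ hits $z+\partial B(\rho)$. Write $U(z)=U'+U''$, where $U'$ is the contribution of the vertices of $(z+B(\rho))\cap\cC(\Gamma[0,\sigma])$.

Since $\rho\le|z|/4$, the path $\Gamma[0,\sigma]$ has a bounded density with respect to the Brownian motion stopped at $\sigma$. Thus the law of $U'$ has a bounded density with respect to that of $U_\rho$.

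We bound $U''$ with Lemma~\ref{lem:cond}(iii) and~\eqref{eq:sums}. The vertices outside $z+B(\rho)$ contribute in mean at most
\[
C\sum_{|y|\le rL,\ |y-z|>\rho}G(z,y)\big(\jb{y-z}^{-2}+\jb y^{-2}\big)\lesssim\log L.
\]
A vertex of $z+B(\rho)$ that is counted in $U''$ has a cluster that meets $\Gamma$ after time $\sigma$. Given $\Gamma_\sigma=z'$, these vertices contribute in mean at most
\[
C\sum_{|y-z|\le\rho}G(z,y)\big(\jb{y-z'}^{-2}+\jb y^{-2}\big)\lesssim1.
\]
So $U''\ge0$ has mean $o(m(r))$. By Proposition~\ref{prop:lln} and Lemma~\ref{lem:apriori}, $z$ is low with $\dQ_{z,0}$-probability at most $C\exp(-c\varepsilon^2L^{1/6})$, and high with $\dQ_{z,0}$-probability $o(1)$. We conclude with Lemma~\ref{lem:cond}(i).
\end{proof}

\subsection{The self-consistent equation}
\begin{proposition}\label{prop:fm}
We have $f(x)\sim(G*\tau)(x)/m(|x|)$ as $|x|\to\infty$, and $m(r)\sim2\fa\sqrt{\log r}$ as $r\to\infty$.
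\end{proposition}

\begin{proof}
Let $r:=|x|$, and keep the notation above. Note that $(G*\tau)(x)\asymp r^{-2}$ and
\begin{equation}\label{eq:outside}
\sum_{z\notin\Omega}G(x,z)\tau(z)\lesssim r^{-2}L^{-2}.
\end{equation}

\noindent\textbf{Lower bound.} Let $H$ be the set of vertices of $\cC_0$ that are not high. From any point of $H$, the SRW makes on average at most $(1+\varepsilon)m(r)$ visits to $H$. By the strong Markov property, given $\varphi$, the SRW started from $x$ therefore hits $H$ with probability at least
\[
\frac{1}{(1+\varepsilon)m(r)}\sum_{z\in H}G(x,z).
\]
We take expectations and use Proposition~\ref{prop:typical} and~\eqref{eq:outside}. This gives
\[
f(x)\ge(1-o(1))\,\frac{(G*\tau)(x)}{(1+\varepsilon)m(r)}.
\]

\noindent\textbf{Upper bound.} Start $X$ from $x$, and let $T$ be its hitting time of $\tC_0$. On $\{T<\infty\}$, the point $X_T$ lies on an edge incident to some $z\in\cC_0$, and the skeleton visits $\{z\}^+$. By Proposition~\ref{prop:typical} and~\eqref{eq:outside}, the probability that this happens with a low vertex $z$ is at most
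\[
C\sum_zG(x,z)\,\dP(z\in\cC_0\text{ and $z$ is low})\lesssim r^{-2}L^{-2}.
\]
This is $o(r^{-2}/m(r))$, since $m(r)\lesssim L$.

In the remaining case, $U(X_T)\ge(1-3\varepsilon)m(r)$ by~\eqref{eq:edge}. By the strong Markov property,
\[
\dE[U(X_T);T<\infty]\le\dE[U(x)]\le(G*\tau)(x).
\]
Markov's inequality now gives
\[
f(x)\le(1+o(1))\,\frac{(G*\tau)(x)}{(1-3\varepsilon)m(r)}.
\]
Letting $\varepsilon\to0$ proves the first statement.

\medskip
\noindent\textbf{Solving the equation.} Since $m(r-1)\sim m(r)$, the first statement yields
\[
m(r)^2-m(r-1)^2=\big(m(r)+m(r-1)\big)\sum_{|x|=r}G(x)f(x)\sim2\sum_{|x|=r}G(x)(G*\tau)(x).
\]
We have $G*\tau\sim\frac2{\pi g}G*G$, and the unit sphere of $\mathbb R^6$ has area $\pi^3$. Summing over $r$ and using~\eqref{eq:green}, we obtain
\[
m(r)^2\sim2\cdot\frac{2}{\pi g}\cdot\frac{27}{\pi^6}\cdot\pi^3\log r=4\fa^2\log r.\qedhere
\]
\end{proof}

\section{The one-arm probability}\label{sec:arm}

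\subsection{Subharmonicity}
For $R\in\mathbb N$, a closed set $K\subset\tZ$ and $y\in\dZ$, define
\[
u_{R,K}(y):=\dE\big[|\varphi^K_y|;\ y\lr\partial B(R)\text{ for }\varphi^K\big],\qquad u(R):=u_{R,\emptyset}(0).
\]
The function $u_{R,K}$ vanishes on $K$, and $u_{R,K}\le u_{R,\emptyset}$. By the Harris inequality, $\theta(R)\lesssim u(R)$.

\begin{lemma}\label{lem:sub}
The function $u_{R,K}$ is subharmonic for the SRW at every $y$ with $|y|<R$.
\end{lemma}

\begin{proof}
Enumerate $\partial B(R)$ as $t_1,t_2,\dots$. Let $K_j$ be the union of $K$ and of the clusters of $t_1,\dots,t_{j-1}$ for $\varphi^K$. The event $\{y\lr\partial B(R)\}$ is the disjoint union of the events $\{t_j\notin K_j,\ y\lr t_j\}$.

Given $K_j$, the field outside $K_j$ is distributed as $\varphi^{K_j}$. For a fixed closed set $K'$ and a vertex $t\notin K'$, the signs of distinct clusters of $\varphi^{K'}$ are independent and uniform. Hence
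\[
\dE[|\varphi^{K'}_y|;y\lr t]=\dE[\varphi^{K'}_y\sgn\varphi^{K'}_t]=\sqrt{\frac2\pi}\,\frac{G_{K'}(y,t)}{\sqrt{G_{K'}(t,t)}}.
\]
It follows that
\[
u_{R,K}(y)=\sqrt{\frac2\pi}\sum_j\dE\bigg[\one_{\{t_j\notin K_j\}}\frac{G_{K_j}(y,t_j)}{\sqrt{G_{K_j}(t_j,t_j)}}\bigg].
\]
For $y\ne t$, the Markov property at the first step of the skeleton shows that $G_{K'}(y,t)$ is at most the average of $G_{K'}(\cdot,t)$ over the neighbours of $y$. So each term of the sum is subharmonic at $y$.
\end{proof}

\subsection{Obstacles}
\begin{lemma}\label{lem:obstacle}
There exists $c_0\in(0,1)$ such that for every large integer $r$, with $a:=m(r)/r^2$, the SRW started from $0$ hits $\cG_a$ before $\partial B(r)$ with probability at least $c_0$.
\end{lemma}

\begin{proof}
We first show that for all $x,y\in\dZ$,
\begin{equation}\label{eq:pair}
\dP(x,y\in\cG_a)\lesssim a\big(a+f^+(y-x)\big).
\end{equation}
The quantity $\one_{\{x,y\in\cG_a\}}/|\psi_x|$ is a functional of $\psi^2$. Apply~\eqref{eq:eisen} to it, with $\varphi+a$ realised as $\psi$. Since $\psi>0$ on $\cG_a$, the left-hand side is $\dP(x,y\in\cG_a)$.

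On the right-hand side, $y$ must lie in an unbounded component of $\{\psi^2/2+\ell>0\}$. This forces either $y\in\cG_a$, or $\cC_y\cap S^+\ne\emptyset$, where $S$ is the skeleton of the added path. Therefore,
\[
\dP(x,y\in\cG_a)\le a\,\dE\big[(2\ell_x)^{-1/2}\big(\one_{\{y\in\cG_a\}}+\one_{\{\cC_y\cap S^+\ne\emptyset\}}\big)\big].
\]
Given $S$, $\varphi$ and $\widetilde\cI$, the variable $\ell_x^{-1/2}$ has bounded mean. Together with~\eqref{eq:ri}, this proves~\eqref{eq:pair}.

Now let $Z$ be the number of visits to $\cG_a$ of the SRW started from $0$ before it hits $\partial B(r)$. By~\eqref{eq:ri}, $\dE[Z]\gtrsim ar^2=m(r)$. By~\eqref{eq:pair},
\[
\dE[Z^2]\le2\sum_{x,y\in B(r)}G(x)G(x,y)\,\dP(x,y\in\cG_a)\lesssim ar^2\big(ar^2+m(r)\big)=2m(r)^2.
\]
The Cauchy-Schwarz inequality gives $\dP(Z>0)\gtrsim1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
By Proposition~\ref{prop:fm}, it is enough to show that $\theta(r)\asymp m(r)/r^2$ for large $r$.

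\medskip
\noindent\textbf{Step 1: a recursion.} Let $r<R$ be large integers, and let $a:=m(r)/r^2$. Set $\cI:=\widetilde\cI\cap\dZ$, so that $\cC(\cI)\subset\cG_a\subset\cC(\cI^+)$.

The set $\cI^+$ is the union of $13$ translates of $\cI$. Each of them has the law of $\cI$ and is independent of $\varphi$. So by~\eqref{eq:ri},
\begin{equation}\label{eq:removed}
\dE[|\varphi_0|;0\in\cC(\cI^+)]\le13\,\dE[|\varphi_0|;0\in\cC(\cI)]\le13a.
\end{equation}

For $N\in\mathbb N$, let $K$ be the union of the clusters $\tC_v$ over $v\in\cI^+\cap B(N)$. By Proposition~\ref{prop:lupu}(b), applied conditionally on $\cI$, and by~\eqref{eq:removed},
\[
u(R)\le13a+\dE[u_{R,K}(0)].
\]
If $x\in\partial B(r)$ is connected to $\partial B(R)$, then it is connected to $x+\partial B(R-r)$. Hence
\[
u_{R,K}(x)\le u_{R,\emptyset}(x)\le u(R-r)\qquad\text{for }x\in\partial B(r).
\]
We apply Lemma~\ref{lem:sub} and optional stopping to an independent SRW started from $0$, stopped when it hits $K\cup\partial B(r)$. Since $u_{R,K}$ vanishes on $K$, we get
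\[
\dE[u_{R,K}(0)]\le u(R-r)\,\dP\big(S\text{ does not hit }K\text{ before }\partial B(r)\big).
\]
As $N\to\infty$, the set $K\cap\dZ$ increases to $\cC(\cI^+)$, which contains $\cG_a$. Lemma~\ref{lem:obstacle} then yields
\begin{equation}\label{eq:rec}
u(R)\le13\,\frac{m(r)}{r^2}+(1-c_0)\,u(R-r).
\end{equation}

\noindent\textbf{Step 2: the upper bound.} Choose $\eta\in(0,1)$ such that $(1-c_0)(1-\eta)^{-2}\le1-c_0/2$. Let $b(R):=R^2u(R)/m(R)$. Take $r=\lfloor\eta R\rfloor$ in~\eqref{eq:rec}. Since $m$ is non-decreasing, we obtain for all large $R$:
\[
b(R)\le C\eta^{-2}+(1-c_0/2)\max_{R'<R}b(R').
\]
By induction, $b$ is bounded. Hence $\theta(R)\lesssim u(R)\lesssim m(R)/R^2$.

\medskip
\noindent\textbf{Step 3: the lower bound.} Let $|x|=2r$. If $0\not\lr\partial B(r)$, then $G(x,\cdot)\gtrsim r^{-4}$ on $\tC_0$. In that case, $X$ started from $x$ hits $\tC_0$ with conditional probability at least $cr^{-4}\capa(\tC_0)$. By Proposition~\ref{prop:fm},
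\[
\dE[\capa(\tC_0);0\not\lr\partial B(r)]\lesssim r^4f(x)\lesssim r^2/m(r).
\]
Let $t:=Mr^4/m(r)^2$ with $M\ge1$. By Markov's inequality and~\eqref{eq:captail},
\[
\theta(r)\ge\dP(\capa(\tC_0)>t)-\frac{Cr^2}{t\,m(r)}\ge\Big(\frac{c}{\sqrt M}-\frac CM\Big)\frac{m(r)}{r^2}.
\]
Taking $M$ to be a large constant concludes the proof.\qed

\section{Volume and capacity}\label{sec:vol}

\subsection{Comparing volume and capacity}
\begin{proposition}\label{prop:compare}
For every $\delta>0$, as $r\to\infty$,
\[
\dP\Big(\big|\,|\cC_0|-m(r)\capa(\tC_0)\big|>\frac{\delta r^4}{m(r)}\Big)=o\Big(\frac{m(r)}{r^2}\Big).
\]
\end{proposition}

\begin{proof}
Fix an integer $\Lambda\ge1$ and $\varepsilon\in(0,1/6)$, and write $m:=m(r)$. Let $E:=\{\cC_0\subset B(\Lambda r)\}$. By Theorem~\ref{thm:main}(i), $\dP(E^c)\lesssim\Lambda^{-2}m/r^2$ for large $r$.

Let $N_-$ and $N_+$ be the numbers of low and high vertices of $\cC_0\cap B(\Lambda r)$. We have $\sum_{|z|<r/L}\tau(z)\lesssim r^2/L^2$. Together with Proposition~\ref{prop:typical}, this gives
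\[
\dE[mN_-+N_+]=o(r^2).
\]

Assume that $E$ holds and that $r$ is large. Then $U$ is the potential of the whole set $\cC_0$. Let $e$ be the equilibrium measure of $\tC_0$. Its potential equals $1$ on $\tC_0$, so
\[
\int U\,de=|\cC_0|.
\]
The measure $e$ is carried by the edges incident to $\cC_0$. It gives bounded mass to each of them, because its potential is at most $1$. By~\eqref{eq:edge},
\[
(1-3\varepsilon)\,m\,\big(\capa(\tC_0)-CN_-\big)\le|\cC_0|.
\]
Conversely, let $H$ be the set of vertices of $\cC_0$ that are not high. Integrating $\sum_{y\in H}G(\cdot,y)$ against $e_H$ gives
\[
|\cC_0|-N_+=|H|\le(1+\varepsilon)\,m\capa(H)\le(1+\varepsilon)\,m\capa(\tC_0).
\]
Combining these two bounds, we have on $E$:
\[
\big|\,|\cC_0|-m\capa(\tC_0)\big|\lesssim\varepsilon\,|\cC_0\cap B(\Lambda r)|+mN_-+N_+.
\]
The right-hand side has mean at most $(C\varepsilon\Lambda^2+o(1))r^2$. By Markov's inequality, the probability in the statement is at most
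\[
C\big(\Lambda^{-2}+\varepsilon\Lambda^2/\delta+o(1)\big)\,m/r^2.
\]
We let $r\to\infty$, then $\varepsilon\to0$, and finally $\Lambda\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(ii) and (iii)}
Let $r$ be the smallest integer such that $r^4/m(r)\ge n$. By Proposition~\ref{prop:fm},
\[
r^4/m(r)\sim n,\qquad m(r)\sim\fa\sqrt{\log n},\qquad m(r)/r^2\sim\sqrt{m(r)/n}.
\]
By~\eqref{eq:captail}, the event $\{|m(r)\capa(\tC_0)-n|\le2\delta n\}$ has probability at most $(C\delta+o(1))\sqrt{m(r)/n}$ for small $\delta$. Together with Proposition~\ref{prop:compare}, this gives
\begin{equation}\label{eq:symdiff}
\dP\big(\{|\cC_0|\ge n\}\,\triangle\,\{\capa(\tC_0)\ge n/m(r)\}\big)=o\big(\sqrt{m(r)/n}\big).
\end{equation}
Using~\eqref{eq:captail} again, we obtain
\[
\dP(|\cC_0|\ge n)\sim\frac{2}{\pi\sqrt g}\sqrt{\frac{m(r)}{n}}\sim\frac{2\sqrt\fa}{\pi\sqrt g}\,\frac{(\log n)^{1/4}}{\sqrt n}.
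\]
This is (ii). In particular, the exceptional event of Proposition~\ref{prop:compare} has vanishing probability conditionally on $|\cC_0|\ge n$, and (iii) follows.\qed

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary~\ref{cor:near}]
Apply Proposition~\ref{prop:ri} with $a=|h|$. The set $\mathcal K^h$ is distributed as the cluster of $0$ in $\{\psi>0\}$ if $h<0$, and in $\{\psi<0\}$ if $h>0$. The bounded components of $\{\psi\neq0\}$ are the components of $\{\varphi\ne0\}$ that miss $\widetilde\cI$. So in both cases,
\[
\dP(n\le|\mathcal K^h|<\infty)=\tfrac12\,\dE\big[e^{-h^2\capa(\tC_0)/2};\ |\cC_0|\ge n\big].
\]
Choose $r$ as in the previous proof. Since $\log n\sim2\log(1/|h|)$, we have $n/m(r)\sim2\lambda/h^2$. By~\eqref{eq:symdiff} and~\eqref{eq:captail}, the right-hand side is equivalent to
\[
\frac12\int_{2\lambda/h^2}^\infty e^{-h^2t/2}\frac{dt}{\pi\sqrt g\,t^{3/2}}.
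\]
The substitution $s=h^2t/2$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
Let $d_r$ be the graph distance in $\cC_0$ from $0$ to $\partial B(r)$. It bounds the effective resistance between them, so $\mathsf t_r\le12\,d_r\,|\cC_0\cap B(r)|$.

Under $\dQ_{0,x}$, the distance $d_r$ is at most the number of visits of the skeleton to $B(r)$, which has mean $O(r^2)$. By Markov's inequality and Lemma~\ref{lem:cond}(i),
\[
\dP(d_r\ge\lambda^{3/4}r^2\mid0\lr x)\lesssim\lambda^{-1/4}.
\]
By Lemma~\ref{lem:cond}(iv) and Proposition~\ref{prop:fm},
\[
\dE\big[|\cC_0\cap B(r)|\,\big|\,0\lr x\big]\lesssim\sum_{y\in B(r)}\big(f^+(y)+r^{-4}\big)\lesssim r^4(\log r)^{-1/2}.
\]
A second application of Markov's inequality concludes the proof.
\end{proof}

\appendix
\section{Appendix: proof of Lemma~\ref{lem:block}}
Throughout, $X$ starts from $x\in\partial B(s)$. We write $\cR:=X[0,\sigma_t]$ and $V:=V_{s,t}$.

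\subsection{The first moment}
Let $\cC^D_y:=\tC^D_y\cap\dZ$, and let $\tau^D(y,w):=\dP(w\in\cC_y^D)$. Let $G^D$ be the Green function of the SRW killed on leaving $D$, and let $d(w)$ be the distance from $w$ to $\dZ\setminus D$.

Suppose that $X$ hits $\tC_y$, but that $\cR$ misses $\tC^D_y$. Then $X$ hits $\tC_y$ after time $\sigma_t$, or $\tC_y$ and $\tC_y^D$ differ on some edge $\mathsf e$ incident to the skeleton. The trace of a cluster on $\mathsf e$ is determined by the endpoints of $\mathsf e$ that it contains, and by the occupation field on $\mathsf e$. So at least one of the following holds:
\begin{enumerate}
\item[(a)] $X$ hits $\tC_y$ after time $\sigma_t$;
\item[(b)] some vertex $w\in S^+$ belongs to $\cC_y\setminus\cC_y^D$;
\item[(c)] some vertex $w\in S^+$ belongs to $\cC^D_y$, and an edge incident to $w$ meets a loop that is not contained in $\widetilde D$.
\end{enumerate}
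We show that $\sum_{y\in D}G(y)f(y-x)\ge\Delta-C$. We then show that the probability of each of (a), (b) and (c), multiplied by $G(y)$ and summed over $y\in D$, is $O(1)$. Together, these bounds give $\dE[V]\ge\Delta-C$.

\medskip
\noindent\textbf{Main term.} Set $y'=y-x$, and keep only the terms with $4s\le|y'|\le t/2$. For these, $y\in D$ and $G(y)\ge G(y')-Cs|y'|^{-5}$. By~\eqref{eq:slow},
\[
\sum_{y\in D}G(y)f(y-x)\ge m(t/2)-m(4s)-Cs\sum_{|y'|\ge4s}|y'|^{-7}\ge\Delta-C.
\]

\noindent\textbf{Case (a).} By the strong Markov property and~\eqref{eq:sums}, the contribution is at most
\[
C\max_{|v|=t}\sum_{|y|<t}G(y)\jb{y-v}^{-2}\lesssim1.
\]

\noindent\textbf{Case (b).} We have $G^D(w,w)\le g$ and $\sup_{v\ne0}G(v)<g$. So Proposition~\ref{prop:lupu}(c) gives $\tau-\tau^D\lesssim G-G^D$ on $D\times\dZ$.

Let $T$ be the exit time from $D$ of a SRW $S'$ started from $y$. Then $(G-G^D)(y,w)=\dE[G(S'_T,w)]$. Since $\dP(w\in S^+)\lesssim G(x,w)$, summing over $w$ shows that the contribution of (b) is at most
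\[
C\sum_{y\in D}G(y)\,\dE\big[(G*G)(S'_T-x)\big].
\]
We split this sum into three parts, using that $G*G$ is superharmonic.
\begin{itemize}
\item For $|y|\le4s$, the expectation is at most $(G*G)(y-x)$. These terms contribute $O(s^{-4}\cdot s^4)$.
\item For $|y|>4s$, exits through $\partial B(t)$ contribute $O(t^2\cdot t^{-2})$ in total.
\item For $|y|>4s$, an exit through $\partial B(s)$ requires hitting $\partial B(4s)$ first. This has probability $O((s/|y|)^4)$, and from there the expectation is $O(s^{-2})$. These terms contribute at most $Cs^2\sum_{|y|>4s}|y|^{-8}\lesssim1$.
\end{itemize}

\noindent\textbf{Case (c).} The loops that are not contained in $\widetilde D$ are independent of $\cC_y^D$. Their occupation time at a vertex $w\in D$ has Laplace transform
\[
\lambda\mapsto\Big(\frac{1+\lambda G^D(w,w)}{1+\lambda g}\Big)^{1/2}.
\]
Letting $\lambda\to\infty$, we see that one of them visits $w$ with probability
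\[
1-\big(G^D(w,w)/g\big)^{1/2}\lesssim g-G^D(w,w)\lesssim d(w)^{-4}.
\]
If $d(w)>2$, such a loop can meet an edge incident to $w$ only by visiting $\{w\}^+$. If $d(w)\le2$, we bound the probability by $1$. By~\eqref{eq:sums}, the contribution of (c) is then at most
\[
C\sum_{w\in D}G(x,w)\,d(w)^{-4}\sum_yG(y)\tau(y,w)\lesssim\sum_{s<j<t}\frac{1}{j\min(j-s,t-j)^4}\lesssim1.
\]

\subsection{The second moment}
For $A\subset\dZ$, let $W(A):=\sum_{y\in A}G(y)$ and $W_D(A):=W(A\cap D)$. Then $V\le W_D(\cC(\cR))$.

\medskip
\noindent\textbf{Step 1: moments of one cluster.} Let $h_q(w):=\dE[W(\cC_w)^q]$. We claim that
\begin{equation}\label{eq:hq}
h_q(w)\lesssim\jb w^{-2}\qquad\text{for }q=1,2,3.
\end{equation}
The case $q=1$ follows from~\eqref{eq:sums}. By Lemma~\ref{lem:cond}(ii),
\[
h_{q+1}(w)\lesssim\sum_yG(y)\sum_{\gamma:w\to y}12^{-|\gamma|}\,\dE[W(\cC(\gamma^+))^q].
\]
Let $A(\gamma):=\sum_{i=0}^{|\gamma|}\jb{\gamma_i}^{-2}$. By the case $q=1$, $\dE[W(\cC(\gamma^+))]\lesssim A(\gamma)$. Hence
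\[
h_2(w)\lesssim\sum_vG(w,v)\jb v^{-2}(G*G)(v)\lesssim\jb w^{-2}.
\]
Next, \eqref{eq:bk} gives
\[
\dE[W(\cC(\gamma^+))^2]\le\dE[W(\cC(\gamma^+))]^2+\sum_{v\in\gamma^+}h_2(v)\lesssim A(\gamma)^2+A(\gamma).
\]
Therefore, applying~\eqref{eq:sums} twice,
\[
h_3(w)\lesssim\jb w^{-2}+\sum_{v,v'}G(w,v)\jb v^{-2}G(v,v')\jb{v'}^{-2}(G*G)(v')\lesssim\jb w^{-2}.
\]

\noindent\textbf{Step 2: a uniform first moment.} Let
\[
M:=\sup_{\xi\in\tZ}\ \sum_{y\in D}G(y)\,\dP(X\text{ started from }\xi\text{ hits }\tC_y).
\]
We claim that $M\lesssim\Delta+1$. Suppose that $\xi$ lies on the edge $\{w,w'\}$. The path $X$ hits $\tC_y$ either on this edge, which requires $y\lr\{w,w'\}$, or after visiting $w$ or $w'$. Since $\tau\le f$, it is enough to bound $\sum_{y\in D}G(y)f(y-w)$ for $w\in\dZ$.

The terms with $|y|\le2\jb w$ contribute $O(1)$ by~\eqref{eq:sums}. For the other terms, $G(y)\asymp G(y-w)$ and $s/2<|y-w|\le2t$. By~\eqref{eq:slow}, they contribute $O(\Delta+1)$. This proves the claim.

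\medskip
\noindent\textbf{Step 3: conclusion.} We apply~\eqref{eq:bk} conditionally on $\cR$. This gives
\begin{equation}\label{eq:second}
\dE[V^2]\le\dE\Big[\dE\big[W_D(\cC(\cR))\,\big|\,\cR\big]^2\Big]+\dE\Big[\sum_KW_D(K)^2\Big],
\end{equation}
where $K$ ranges over the distinct sets $\cC_v$ with $v\in\cC(\cR)$.

The first term is at most
\[
\sum_{y,y'\in D}G(y)G(y')\,\dP(X\text{ hits both }\tC_y\text{ and }\tC'_{y'}),
\]
where $\tC'_{y'}$ is taken in an independent copy of $\varphi$. Applying the strong Markov property at the first of the two hitting times bounds this sum by $2M^2$.

By the Cauchy-Schwarz inequality, the second term of~\eqref{eq:second} is at most
\[
\dE\Big[\sum_KW_D(K)\Big]^{1/2}\,\dE\Big[\sum_KW(K)^3\Big]^{1/2}.
\]
The first expectation is at most $M$. Each set $K$ contains a vertex of $S^+\cap B(t+1)$. So by~\eqref{eq:hq}, \eqref{eq:sums} and Lemma~\ref{lem:apriori}, the second expectation is at most
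\[
C\sum_{w\in B(t+1)}G(x,w)\jb w^{-2}\lesssim\log t\lesssim m(t)^2.
\]
Altogether, $\dE[V^2]\lesssim M^2+M^{1/2}m(t)$, and Step 2 concludes the proof.\qed

\begin{thebibliography}{DPR24b}

\bibitem[CCF26]{CCF} M.~Cabezas, D.~A. Croydon and A.~Fribergh. Scaling limits of random walks on critical percolation clusters. arXiv:2612.14042.

\bibitem[CD24a]{CDlow} Z.~Cai and J.~Ding. One-arm probabilities for metric graph Gaussian free fields below and at the critical dimension. Preprint, 2024.

\bibitem[CD24b]{CDiic} Z.~Cai and J.~Ding. Incipient infinite clusters and volume growth for Gaussian free fields and loop soups on metric graphs. arXiv:2412.05709.

\bibitem[CD25]{CDhigh} Z.~Cai and J.~Ding. One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions. \emph{Probab. Theory Related Fields}, 2025.

\bibitem[\v{C}L25]{CL} J.~\v{C}ern\'y and R.~Locher. Scaling limits for the critical level-set percolation of the Gaussian free field on regular trees. arXiv:2510.14786.

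\bibitem[CK23]{CK} G.~Conchon-Kerjan. Speed of the random walk on the supercritical Gaussian Free Field percolation on regular trees. arXiv:2304.08647.

\bibitem[DW20]{DW} J.~Ding and M.~Wirth. Percolation for level-sets of Gaussian free fields on metric graphs. \emph{Ann. Probab.} 48, 2020.

\bibitem[DPR22]{DPR22} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Cluster capacity functionals and isomorphism theorems for Gaussian free fields. \emph{Probab. Theory Related Fields} 183, 2022.

\bibitem[DPR23a]{DPR23} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Critical exponents for a percolation model on transient graphs. \emph{Invent. Math.} 232, 2023.

\bibitem[DPR23b]{DPRarm} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Arm exponent for the Gaussian free field on metric graphs in intermediate dimensions. Preprint, 2023.

\bibitem[DPR24a]{DPRlow} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Critical one-arm probability for the metric Gaussian free field in low dimensions. Preprint, 2024.

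\bibitem[DPR24b]{DPRvol} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. Cluster volumes for the Gaussian free field on metric graphs. Preprint, 2024.

\bibitem[EGG78]{EGG} J.~W. Essam, D.~S. Gaunt and A.~J. Guttmann. Percolation theory at the critical dimension. \emph{J. Phys. A} 11, 1978.

\bibitem[GN24]{GN} S.~Ganguly and K.~Nam. The ant on loops: Alexander-Orbach conjecture for the critical level set of the Gaussian free field. arXiv:2403.02318.

\bibitem[GHL26]{GHL} C.~Gu, T.~Hutchcroft and X.~Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

\bibitem[Hut25]{Hut} T.~Hutchcroft. Critical long-range percolation III: the upper critical dimension. Preprint, 2025.

\bibitem[KN11]{KN} G.~Kozma and A.~Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem[Law91]{Lawler} G.~F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

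\bibitem[Lup16]{Lupu} T.~Lupu. From loop clusters and random interlacements to the free field. \emph{Ann. Probab.} 44, 2016.

\bibitem[MR06]{MR} M.~B. Marcus and J.~Rosen. \emph{Markov Processes, Gaussian Processes, and Local Times}. Cambridge University Press, 2006.

\bibitem[Szn16]{Szn} A.-S. Sznitman. Coupling and an application to level-set percolation of the Gaussian free field. \emph{Electron. J. Probab.} 21, 2016.

\bibitem[Wer21]{W21} W.~Werner. On clusters of Brownian loops in $d$ dimensions. In \emph{In and Out of Equilibrium 3: Celebrating Vladas Sidoravicius}. Birkh\"auser, 2021.

\bibitem[Wer25]{W25} W.~Werner. A switching identity for cable-graph loop soups and Gaussian free fields. Preprint, 2025.

\end{thebibliography}
\end{document}
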